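\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BV}{{\mathbb V}}
\newcommand{\BX}{{\mathbb X}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CU}{{\mathcal U}}
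\newcommand{\CX}{{\mathcal X}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\FU}{{\mathfrak U}}
\newcommand{\FW}{{\mathfrak W}}
\newcommand{\Fa}{{\mathfrak a}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\val}{val}

\title[The Stein property]{Special cycles and the Stein property of local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every local Shimura variety is a Stein space, as conjectured by Hansen. The main step is a descent theorem: a quasi-compact, separated and reduced rigid space is affinoid if one of its pro-finite \'etale covers is closed in an affinoid perfectoid space. As an application, we construct equations for special cycles on unitary Rapoport-Zink spaces with minuscule parahoric level structure.
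\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section1}

In \cite{KR}, Kudla and Rapoport introduced special divisors on unitary Rapoport-Zink spaces of hyperspecial level. Their conjecture on the intersection numbers of these divisors is now a theorem of Li and Zhang \cite{LZ}. Cho \cite{Cho1,Cho2} extended the problem to the spaces $\CN^h(1,n-1)$ of minuscule parahoric level, which carry two families of divisors $\CZ(x)$ and $\CY(y)$. After the work of Cho, He and Zhang \cite{CHZ}, the Kudla-Rapoport conjecture at this level was proved by Luo \cite{Luo}. A conjecture at Iwahori level is proposed in \cite{CHLZ}.

Luo's proof passes to a global Shimura variety and uses the linear relations among special divisors there. It is natural to ask whether the Rapoport-Zink space itself has enough functions to cut out its special cycles and to produce relations among them. This is not visible on the formal scheme, whose reduced locus is in general an infinite connected union of projective varieties. The expected answer is part of a conjecture of Hansen \cite{Han} on all local Shimura varieties, and the purpose of this paper is to prove that conjecture.

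Let us state the results precisely. Let $p$ be any prime and let $(G,b,\mu)$ be a local Shimura datum over $\BQ_p$. Let $L$ be the completed maximal unramified extension of its reflex field. For each compact open subgroup $K\subset G(\BQ_p)$, Scholze and Weinstein \cite{SW2} constructed the local Shimura variety $\CM_K$ predicted in \cite{RV}. It is a smooth rigid space over $L$. A rigid space is called \emph{Stein} if it is the union of affinoid open subsets $V_0\subset V_1\subset\cdots$, each of which is a relatively compact Weierstrass domain in the next one.

\begin{conjecture}(Hansen \cite{Han})\label{conjecture}
For every $(G,b,\mu)$ and every $K$, the rigid space $\CM_K$ is Stein.
\end{conjecture}

The earlier cases known to us rest on an explicit description of the space. The main ones are the Lubin-Tate tower, which lies over an open ball, and the Drinfeld tower (see \cite{SS}).

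\begin{theorem}(Theorem \ref{theorem4.4})\label{theorem1.2}
Conjecture \ref{conjecture} holds.
\end{theorem}

There is no assumption on $G$, $b$, $K$ or $p$, and no global Shimura variety is used. The theorem has the following standard consequences.

\begin{corollary}(Corollary \ref{corollary4.5})
Every coherent sheaf on $\CM_K$ is generated by its global sections and has no higher cohomology. For $\ell\neq p$, the compactly supported geometric \'etale cohomology of $\CM_K$ with coefficients in $\BZ/\ell^m$ vanishes in degrees less than $\dim\CM_K$.
\end{corollary}

For special cycles we obtain the next theorem. Its second part is a local counterpart of the existence of Borcherds products. We do not prove any new formula for intersection numbers here.

\begin{theorem}(Theorem \ref{theoremA})\label{theorem1.4}
Let $\CN=\CN^h(1,n-1)$, and let $\CN_\eta$ be its generic fiber.
\begin{enumerate}
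\item The space $\CN_\eta$ is Stein. The ideal of any intersection of $\CZ$- and $\CY$-cycles in $\CN_\eta$ is generated by global holomorphic functions.
\item For each quasi-compact open $U\subset\CN_\eta$, there is a projective subscheme $\Sigma\subset\CN_{\mathrm{red}}$ with the following property. If a linear combination $D$ of $\CZ$- and $\CY$-divisors has degree zero on all curves in $\Sigma$, then a positive multiple $mD$ is the divisor of a meromorphic function on $U$. The valuation of this function at a point is the intersection number of that point with $mD$.
\end{enumerate}
\end{theorem}

Let us explain the proof of Theorem \ref{theorem1.2}. At infinite level, a point of $\CM_\infty$ is a modification of vector bundles on the Fargues-Fontaine curve. Therefore $\CM_\infty$ is closed in a Banach-Colmez space. For Rapoport-Zink spaces this description goes back to \cite{SW1}. Two difficulties separate it from the conjecture.

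First, a Banach-Colmez space need not be perfectoid, and the modification has a pole at the point of the curve which gives $\CM_K$ its rigid structure. We evaluate at many other points of the curve instead. This embeds $\CM_\infty$ in a product of affine lines over \emph{different} untilts. The resulting coordinates are not holomorphic functions on $\CM_\infty$.

Second, one has to return to finite level. Even a holomorphic function at infinite level is a priori only locally a limit of functions at finite level. The following theorem deals with both points.

\begin{theorem}(Theorem \ref{theorem3.1})\label{theorem1.5}
Let $U$ be a quasi-compact, separated and reduced rigid space over a complete discretely valued extension of $\BQ_p$. The following are equivalent.
\begin{enumerate}
\item $U$ is affinoid.
\item Some pro-finite \'etale cover of $U$ is affinoid perfectoid.
\item Some pro-finite \'etale cover of $U$ admits, as a diamond, a closed immersion into an affinoid perfectoid space of characteristic $p$.
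\end{enumerate}
\end{theorem}

In (3), no compatibility with the untilt is required. This is because we only use the absolute values and the reductions of the functions on the ambient space, and these do not depend on the untilt. They descend to a finite cover of $U$. There they give a formal model which has an ample vertical divisor, and whose reduced special fiber is proper over an affine space. The ample divisor bounds the torsion in coherent cohomology. It follows that high $p$-th powers of functions on the special fiber lift to the formal model. This lifting step cannot be omitted, since the vanishing of coherent cohomology alone does not force a rigid space to be affinoid \cite{Liu}.

Several ingredients have earlier forms. Scholze \cite{Sch2} glued formal models with ample line bundles out of approximations of sections at infinite level. The use of $p$-th powers to extend sections across thickenings is familiar from Keel's work \cite{Kee}. Units modulo principal units were used by Heuer \cite{Heu} to study line bundles on perfectoid covers. Our treatment of Banach-Colmez spaces follows \cite[Chapter II]{FS}.

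The paper is organized as follows. Section \ref{section2} contains the background on diamonds, local Shimura varieties and special cycles. In Section \ref{section3}, we prove Theorem \ref{theorem1.5}, together with a version for Weierstrass domains. In Section \ref{section4}, we construct the embedding of $\CM_\infty$ and prove Theorem \ref{theorem1.2}. Theorem \ref{theorem1.4} is proved in Appendix \ref{appendix}.

\section{Local Shimura varieties and special cycles}\label{section2}
In this section, we fix notation and state the results that we will quote.

\subsection{Rigid spaces and diamonds}
Let $L$ be a complete discretely valued extension of $\BQ_p$, with uniformizer $\varpi$ and residue field $k$. Rigid spaces over $L$ are regarded as adic spaces. For a Tate ring $A$, we write $A^\circ$ for the power-bounded elements, $A^{\circ\circ}$ for the topologically nilpotent elements, and $\widetilde A=A^\circ/A^{\circ\circ}$.

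If $A$ is a reduced affinoid $L$-algebra, then $A^\circ$ is topologically of finite type over $O_L$, and $\widetilde A$ is a finitely generated $k$-algebra. A finite map of affinoid algebras has finite reduction. See \cite[Sections 6.3, 6.4]{BGR}.

A \emph{Weierstrass domain} in an affinoid $V$ is a subset $\{|F_1|\leq 1,\dots,|F_s|\leq 1\}$ with $F_j\in\CO(V)$. An affinoid open $V'\subset V$ is \emph{relatively compact} if the image of $\widetilde{\CO(V)}$ in $\widetilde{\CO(V')}$ is integral over $k$. This agrees with the usual definition by \cite[Section 2.5]{Ber}.

\begin{definition}
Let $U$ be a quasi-compact separated rigid space. A \emph{pro-finite \'etale cover} of $U$ is a diamond $U_\infty=\varprojlim U_i^\diamond$, where $(U_i)$ is a cofiltered system of finite \'etale covers of $U$ in which all maps are surjective.
\end{definition}

We will use the following facts.

\begin{enumerate}
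\item[(D1)] We have $|U_\infty|=\varprojlim|U_i|$. Quasi-compact open subsets of $U_\infty$, finite \'etale covers of $U_\infty$, and maps between such covers come from some $U_i$ (\cite[11.22, 11.23, 15.6]{Sch3}).
\item[(D2)] Let $Z\to P$ be a closed immersion of diamonds, with $P$ perfectoid. Then $|Z|$ is a closed subspace of $|P|$. A map $T\to P$ factors through $Z$ if and only if it sends $|T|$ into $|Z|$ (\cite[10.7, 11.20]{Sch3}).
\item[(D3)] Every affinoid $W$ has a pro-finite \'etale cover $\varprojlim W^{(j)}$ which is a torsor under a profinite group $\Delta=\varprojlim\Delta_j$, and for which the uniform completion of $\varinjlim\CO(W^{(j)})$ is perfectoid (\cite[15.3]{Sch3}, following Colmez).
\end{enumerate}

For a perfectoid ring $B$, the multiplicative map $B^\flat\to B$, $f\mapsto f^\sharp$, preserves absolute values at all points. It induces a ring isomorphism $\widetilde{B^\flat}\simeq\widetilde B$, through which the rings of integral elements of $B^\flat$ and $B$ correspond.

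\subsection{Local Shimura varieties}
A local Shimura datum consists of a connected reductive group $G$ over $\BQ_p$, a conjugacy class $\mu$ of minuscule cocharacters, and an element $b\in B(G,\mu^{-1})$. Take $L$ as in the introduction, and let $C$ be the completion of an algebraic closure $\overline L$. For a perfectoid space $S$ over $C^\flat$, let $X_S$ be the Fargues-Fontaine curve. The untilt $C$ defines a closed point $\infty$ of $X_{C^\flat}$, and hence a divisor on each $X_S$. Let $\CE_1$ be the trivial $G$-bundle and $\CE_b$ the $G$-bundle attached to $b$.

The space $\CM_K$ is smooth, separated and partially proper over $L$. There is a $K$-torsor $\CM_\infty\to\CM_K^\diamond$. Its base change $\CM_{\infty,C}$ sends $S$ to the set of isomorphisms
\begin{equation*}
\alpha:\CE_1|_{X_S\setminus\infty}\simeq\CE_b|_{X_S\setminus\infty}
\end{equation*}
which are meromorphic along $\infty$ and bounded by $\mu$. The last condition says that the associated point of the $B_{\mathrm{dR}}^+$-Grassmannian $\Gr_G$ lies in a fixed Schubert variety, which is closed in $\Gr_G$. We refer to \cite[Lectures 19, 23, 24]{SW2} and \cite[Section IX.3]{FS}.

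For a vector bundle $\CF$ on $X_{C^\flat}$, let $\BC(\CF)$ be the functor $S\mapsto H^0(X_S,\CF)$. We need two facts from \cite[II.2.16, II.3.4, II.3.5]{FS}.

\begin{enumerate}
\item[(B1)] $\BC(\CF)$ is a locally spatial diamond, separated over $\Spd C^\flat$.
\item[(B2)] If all slopes of $\CF$ are negative, then $\BC(\CF)=0$, and $S\mapsto H^1(X_S,\CF)$ is a locally spatial diamond $\BC(\CF[1])$, separated over $\Spd C^\flat$.
\end{enumerate}

\subsection{Special cycles}\label{subsection2.3}
Here $p$ is odd, $F/\BQ_p$ is finite and unramified, and $E/F$ is the unramified quadratic extension. For $0\leq h\leq n$, let $\CN=\CN^h_{E/F}(1,n-1)$ be the formal scheme over $O_{\breve E}$ of \cite[Section 2]{Cho2}. It classifies strict formal $O_F$-modules $X$ with an $O_E$-action of signature $(1,n-1)$, a polarization of type $h$, and a quasi-isogeny of height zero to a framing object $\BX$.

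Let $\BV$ be the hermitian space of special homomorphisms. For nonzero $x,y\in\BV$, the cycle $\CZ(x)$ is the locus where $x$ lifts to a homomorphism into $X$. The cycle $\CY(y)$ is the locus where $\lambda_{\BX}\circ y$ lifts to a homomorphism into $X^\vee$. Both are relative Cartier divisors or empty, by \cite[Proposition 2.3]{Cho2}.

\section{Affinoid spaces and perfectoid covers}\label{section3}
In this section, we prove the following theorem. It gives the implication (3)$\Rightarrow$(1) of Theorem \ref{theorem1.5}. The implication (1)$\Rightarrow$(2) is (D3), and (2)$\Rightarrow$(3) is clear.

\begin{theorem}\label{theorem3.1}
Let $U$ be a quasi-compact, separated and reduced rigid space over $L$, and let $U_\infty$ be a pro-finite \'etale cover of $U$. Assume that there is a closed immersion of $U_\infty$ into an affinoid perfectoid space $P=\Spa(R,R^+)$ of characteristic $p$.
\begin{enumerate}
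\item The space $U$ is affinoid.
\item Let $u_1,\dots,u_s\in R$. If $U'\subset U$ is an open subset whose preimage in $U_\infty$ is the locus $\{|u_1|\leq 1,\dots,|u_s|\leq 1\}$, then $U'$ is a Weierstrass domain in $U$.
\end{enumerate}
\end{theorem}

\subsection{Descent to finite level}

\begin{lemma}\label{lemma3.2}
Let $V'\to V$ be a finite \'etale surjection of quasi-compact separated rigid spaces, with $V'$ affinoid. Then $V$ is affinoid. Moreover, an open subset of $V$ is a Weierstrass domain if its preimage in $V'$ is one.
\end{lemma}
\begin{proof}
We may assume that $V$ and $V'$ are connected. A Galois closure is finite over $V'$, hence affinoid. So we may also assume that $V'\to V$ is Galois, with group $\Gamma$. By \cite[6.3.3]{BGR}, the algebra $A=\CO(V')^\Gamma$ is affinoid and $\CO(V')$ is finite over it. Since $\Gamma$ acts freely on geometric points, $V'$ is a $\Gamma$-torsor over $\Spa(A,A^\circ)$. Thus $V=V'/\Gamma=\Spa(A,A^\circ)$.

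Suppose that the preimage of $W\subset V$ is defined by $|F_j|\leq 1$. This preimage is $\Gamma$-stable. Hence $W$ is the locus where all coefficients of the polynomials $\prod_{\gamma\in\Gamma}(T-\gamma F_j)\in A[T]$ have absolute value at most $1$.
\end{proof}

Let $W$ be a reduced affinoid and $W_\infty=\varprojlim W_i^\diamond$ a pro-finite \'etale cover. Choose $W^{(j)}$ and $\Delta$ as in (D3). Let $B^+$ be the $p$-adic completion of
\begin{equation*}
\varinjlim_{i,j}\CO(W_i\times_WW^{(j)})^\circ,
\end{equation*}
and put $B=B^+[1/p]$. Then $\Spa(B,B^+)$ is an affinoid perfectoid $\Delta$-torsor over $W_\infty$. We call $B$ a \emph{covering algebra} of $W_\infty$. The maps from $\Spa(B,B^+)$ to the spaces $W_i\times_WW^{(j)}$ are surjective. In particular, each $\widetilde{\CO(W_i)}$ is a subring of $\widetilde B$.

We write $f\equiv f'$ if $f-f'$ is topologically nilpotent. This means that $|f-f'|<1$ at every point of rank one, so it can be tested on a cover and it is preserved by restriction.

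\begin{lemma}\label{lemma3.3}
Let $f,f_0,\dots,f_m\in B$ be $\Delta$-invariant.
\begin{enumerate}
\item Assume that $f_0,\dots,f_m$ generate the unit ideal, and that the rational subset $\{|f_c|\leq|f_0|\text{ for all }c\}$ is the preimage of a quasi-compact open $W'\subset W_i$. Then $W'$ is affinoid.
\item If $f\in B^\times$, then there are $i$, $d\geq 1$ and $H\in\CO(W_i)^\times$ with $H/f^d\equiv 1$.
\item If $f\in B^+$, then there are $i$, $e\geq 0$ and $H\in\CO(W_i)^\circ$ with $H\equiv f^{p^e}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A rational subset does not change when its defining functions are slightly perturbed. So the preimage of $W'$ in some $W_{i'}\times_WW^{(j)}$ is a rational subset. Now apply Lemma \ref{lemma3.2}.

(2) By density, there is a function $f'$ on some $W_i\times_WW^{(j)}$ with $f'/f\equiv 1$. It has no zeros. Since $f$ is invariant, we have $\delta(f')/f\equiv 1$ for all $\delta\in\Delta_j$. Take $H=\prod_{\delta\in\Delta_j}\delta(f')$ and $d=|\Delta_j|$.

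(3) Choose a power-bounded $f'$ on some $W_i\times_WW^{(j)}$ with $f'\equiv f$. Write $|\Delta_j|=p^ed'$ with $p\nmid d'$. The polynomial $\prod_{\delta\in\Delta_j}(T-\delta(f'))$ has coefficients in $\CO(W_i)^\circ$, and its image in $\widetilde B[T]$ is $(T^{p^e}-f^{p^e})^{d'}$. Take for $H$ the coefficient of $T^{p^e(d'-1)}$ divided by $-d'$.
\end{proof}

\subsection{A formal model with an ample vertical divisor}
From now on we are in the situation of Theorem \ref{theorem3.1}, and we put $u_0=1$. By Lemma \ref{lemma3.2}, we may replace $U$ by any $U_i$ in its tower. We will refer to this as \emph{raising the level}.

\begin{lemma}\label{lemma3.4}
After raising the level, there are elements $g_0,\dots,g_m\in R$ generating the unit ideal, and affinoid open subsets $W_0,\dots,W_m\subset U$, with the following properties. Put $P_a=\{|g_c|\leq|g_a|\text{ for all }c\}\subset P$.
\begin{enumerate}
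\item The preimage $W_{a,\infty}$ of $W_a$ in $U_\infty$ is $U_\infty\cap P_a$.
\item For each $a$, there is an index $j(a)$ such that $|u_j|\leq|u_{j(a)}|$ on $P_a$ for all $0\leq j\leq s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the open subsets $\Omega\subset P$ such that $\Omega\cap|U_\infty|$ lies over an affinoid open of $U$, and such that one of the $|u_j|$ is maximal throughout $\Omega$. They cover $P$ by (D2). By \cite[Lemma 2.6]{Hub1}, this covering is refined by one of the form $(P_a)$. By (D1), after raising the level, $U_\infty\cap P_a$ is the preimage of a quasi-compact open $W_a$. It lies in an affinoid open $W\subset U$. Apply Lemma \ref{lemma3.3} (1) to $W$ and the functions $g_c^\sharp$. We find that $W_a$ is affinoid.
\end{proof}

Put $A_a=\CO(W_a)$, and choose a covering algebra $B_a$ of $W_{a,\infty}$. We keep $B_a$ fixed when we raise the level. Elements $t\in R^+$ and the quotients $g_c/g_a$ have classes in $\widetilde{B_a^\flat}=\widetilde B_a$. We denote these classes by $[t]$ and $[g_c/g_a]$. The next lemma is where we use that $U_\infty$ is stable under specialization in $P$.

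\begin{lemma}\label{lemma3.5}
There are $t_1,\dots,t_N\in R^+$ such that, for every $a$, every element of $\widetilde A_a$ is integral over the $k$-subalgebra of $\widetilde B_a$ generated by the $[t_\nu]$ and the $[g_c/g_a]$. This property is preserved by raising the level.
\end{lemma}
\begin{proof}
Fix $a$ and write $B=B_a$. Let $B_1\subset B^{\flat+}$ be the integral closure in $B^\flat$ of the subring generated by $B^{\flat\circ\circ}$, the image of $R^+$, and the $g_c/g_a$. It is a ring of integral elements, and we have maps
\begin{equation*}
\Spa(B^\flat,B^{\flat+})\longrightarrow\Spa(B^\flat,B_1)\longrightarrow P_a.
\end{equation*}
The first two spaces have the same points of rank one. These points map into $|U_\infty|$, and every point of $\Spa(B^\flat,B_1)$ is a specialization of one of them. Since $|U_\infty|$ is closed, (D2) shows that the second map factors through $W_{a,\infty}$.

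We obtain a map $\Spa(B^\flat,B_1)\to W_a^\diamond$ which extends the given map on $\Spa(B^\flat,B^{\flat+})$. The associated untilt of $B^\flat$ is therefore $B$, and the associated homomorphism is the given map $A_a\to B$. Hence $A_a^\circ$ maps into the ring of integral elements of $B$ which corresponds to $B_1$. In other words,
\begin{equation*}
\widetilde A_a\subset B_1/B^{\flat\circ\circ}.
\end{equation*}
The ring on the right is integral over the subring generated by the $[g_c/g_a]$ and all $[t]$ with $t\in R^+$. Since each $\widetilde A_a$ is finitely generated over $k$, finitely many $t$ suffice. Finally, raising the level replaces $\widetilde A_a$ by a finite extension.
\end{proof}

Now apply Lemma \ref{lemma3.3} (3) to the functions $t_\nu^\sharp$, $(g_c/g_a)^\sharp$ and $(u_j/u_{j(a)})^\sharp$. We raise the level, and we replace all of the $t_\nu$, $g_c$, $u_j$ by their $p^e$-th powers for a common large $e$. This changes neither $U'$ nor the conclusions of Lemmas \ref{lemma3.4} and \ref{lemma3.5}. We then have
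\begin{equation}\label{eq3.1}
[t_\nu],\quad[g_c/g_a],\quad[u_j/u_{j(a)}]\ \in\ \widetilde A_a.
\end{equation}
By Lemma \ref{lemma3.3} (2), after raising the level once more, there are an integer $d\geq 1$ independent of $a$, and units $H_a,H_a'\in A_a^\times$, with
\begin{equation}\label{eq3.2}
H_a/(g_a^\sharp)^d\equiv 1,\qquad H_a'/(u_{j(a)}^\sharp)^d\equiv 1.
\end{equation}
The level is fixed from here on.

\begin{proposition}\label{proposition3.6}
The formal schemes $\FW_a=\Spf A_a^\circ$ glue to a flat formal model $\FU$ of $U$, topologically of finite type over $O_L$. Let $Y$ be its reduced special fiber.
\begin{enumerate}
\item The classes $[t_\nu]$ and $[g_c/g_a]$ define a finite morphism $\phi:Y\to\BA^N_k\times\BP^m_k$.
\item The $H_a$ generate an invertible submodule $\CI\subset\CO_\FU[1/\varpi]$, and $\CI|_Y\simeq\phi^*\CO(d)$.
\item The $H_a'$ generate an invertible submodule $\CJ\subset\CO_\FU[1/\varpi]$, and $\CJ|_Y$ is generated by global sections $\sigma_0,\dots,\sigma_s$.
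\end{enumerate}
\end{proposition}
\begin{proof}
Let $w\in A_a^\circ$ lift $[g_c/g_a]$. Since $w\equiv(g_c/g_a)^\sharp$, the intersection $W_a\cap W_c$ is the locus $|w|=1$ in $W_a$. The ring $A_a^\circ[1/w]$ is integrally closed in $A_a[1/w]$, so its completion is $\CO(W_a\cap W_c)^\circ$. Thus $\Spf\CO(W_a\cap W_c)^\circ$ is open in both $\FW_a$ and $\FW_c$, and we glue along these open subsets.

We have $Y=\bigcup_a\Spec\widetilde A_a$. The classes in \eqref{eq3.1} are compatible on overlaps, so they define $\phi$. The preimage of the $a$-th standard chart is $\Spec\widetilde A_a$, which is finite over that chart by Lemma \ref{lemma3.5}. This proves (1).

By \eqref{eq3.2}, the quotient $H_c/H_a$ is a unit on $\FW_a\cap\FW_c$, with reduction $[g_c/g_a]^d$. This proves (2). In the same way, $H_c'/H_a'$ is a unit with reduction $[u_{j(c)}/u_{j(a)}]^d$. So $\CJ$ is invertible, and the local sections $[u_j/u_{j(a)}]^dH_a'$ glue to a section $\sigma_j$ of $\CJ|_Y$. The section $\sigma_{j(a)}$ generates $\CJ|_Y$ on the $a$-th chart.
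\end{proof}

\subsection{Lifting of sections}
By Proposition \ref{proposition3.6}, the scheme $Y$ is projective over $\BA^N_k$ and $\CI|_Y$ is ample. We compute cohomology on $\FU$ by the \v{C}ech complex of the affine covering $(\FW_a)$. Let $\Fa\subset\CO_\FU$ be the ideal of $Y$. It contains $\varpi$, and some power of it is contained in $\varpi\CO_\FU$.

\begin{lemma}\label{lemma3.7}
There is an integer $\kappa\geq 0$ such that $\varpi^\kappa H^1(\FU,\CJ^l)=0$ for all $l\geq 0$.
\end{lemma}
\begin{proof}
Let $Y'$ be the relative spectrum of $\bigoplus_{l\geq 0}\CJ^l|_Y$ over $Y$. The sections $\sigma_j$ embed $Y'$ as a closed subscheme of $Y\times\BA^{s+1}_k$. So $Y'$ is projective over $\BA^{N+s+1}_k$, and the pullback of $\CI$ to $Y'$ is ample. Let $\CG$ be a coherent sheaf on $Y$. Serre's vanishing theorem on $Y'$ gives
\begin{equation*}
\bigoplus_{l\geq 0}H^1(Y,\CG\otimes\CJ^l\otimes\CI^r)=0
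\end{equation*}
for all large $r$. The sheaf $\CO_\FU/\varpi$ has a finite filtration whose graded pieces are coherent sheaves on $Y$. Hence there is one $r$ such that $H^1(\FU,\CJ^l\CI^r/\varpi)=0$ for all $l\geq 0$.

The \v{C}ech complex of $\CJ^l\CI^r$ is $\varpi$-adically complete and has no $\varpi$-torsion. By what we just proved, each $1$-cocycle is a coboundary plus $\varpi$ times a $1$-cocycle. Iterating, we get $H^1(\FU,\CJ^l\CI^r)=0$.

Choose $\kappa_1,\kappa_2\geq 0$ with $\varpi^{\kappa_1}\CO_\FU\subset\CI^r\subset\varpi^{-\kappa_2}\CO_\FU$. Multiplication by $\varpi^{\kappa_1+\kappa_2}$ on $\CJ^l$ factors through $\CJ^l\CI^r$. So $\kappa=\kappa_1+\kappa_2$ works.
\end{proof}

\begin{lemma}\label{lemma3.8}
Let $l\geq 0$ and $\sigma\in H^0(Y,\CJ^l|_Y)$. For all large $e$, the section $\sigma^{p^e}$ lifts to $H^0(\FU,\CJ^{lp^e})$.
\end{lemma}
\begin{proof}
Lift $\sigma$ to $\tau_a\in H^0(\FW_a,\CJ^l)$. On overlaps, $\tau_a-\tau_c\in\Fa\CJ^l$. Since $p\in\Fa$, induction on $e$ gives $\tau_a^{p^e}-\tau_c^{p^e}\in\Fa^{e+1}\CJ^{lp^e}$. For large $e$ we can therefore write
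\begin{equation*}
\tau_a^{p^e}-\tau_c^{p^e}=\varpi^{\kappa+1}z_{ac},
\end{equation*}
where $(z_{ac})$ is a $1$-cocycle of $\CJ^{lp^e}$. Here it matters that $\kappa$ does not depend on $e$. By Lemma \ref{lemma3.7}, we have $\varpi^\kappa z_{ac}=z_a-z_c$ for some sections $z_a$. The sections $\tau_a^{p^e}-\varpi z_a$ glue to the required lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem3.1}]
(1) By Lemma \ref{lemma3.8} with $l=0$, there are $T_1,\dots,T_N\in H^0(\FU,\CO_\FU)$ lifting the $[t_\nu]^{p^e}$. They define a morphism
\begin{equation*}
\FU\longrightarrow\Spf O_L\langle T_1,\dots,T_N\rangle.
\end{equation*}
On reduced special fibers, it is the proper map $Y\to\BA^N_k$ followed by a finite map. So it is proper, and $\CI$ is ample on its special fiber. After multiplying $\CI$ by a power of $\varpi$, we may assume that $\CI$ is an ideal of $\CO_\FU$ containing a power of $\varpi$.

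We apply Grothendieck's existence theorem \cite[5.1.4, 5.4.5]{EGA}. The formal scheme $\FU$ is the completion of a projective scheme $\CX$ over $O_L\langle T_1,\dots,T_N\rangle$. The ideal $\CI$ comes from an ample invertible ideal of $\CO_\CX$ containing a power of $\varpi$. On $\CX[1/\varpi]$ this ideal is the structure sheaf, so $\CX[1/\varpi]$ is quasi-affine. It is also proper over $L\langle T_1,\dots,T_N\rangle$, and hence it is finite over this ring. By properness, $U$ is the analytification of $\CX[1/\varpi]$. Thus $U$ is finite over a closed polydisc, and so it is affinoid.

(2) By Lemma \ref{lemma3.8} with $l=1$, the $\sigma_j^{p^e}$ lift to sections $F_j\in H^0(\FU,\CJ^{p^e})\subset\CO(U)$. They generate $\CJ^{p^e}$ by Nakayama's lemma. By \eqref{eq3.2}, at every point of $W_{a,\infty}$ we have
\begin{equation*}
\max_j|F_j|=|H_a'|^{p^e}=\max(1,|u_1|,\dots,|u_s|)^{dp^e}.
\end{equation*}
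Therefore $U'=\{|F_0|\leq 1,\dots,|F_s|\leq 1\}$.
\end{proof}

\section{The Stein property of local Shimura varieties}\label{section4}
In this section, we construct the closed immersions needed for Theorem \ref{theorem3.1}, and we deduce Conjecture \ref{conjecture}. Products of diamonds are taken over $\Spd C^\flat$.

\subsection{An embedding at infinite level}

\begin{lemma}\label{lemma4.1}
There are a vector bundle $\CF$ on $X_{C^\flat}$ and a closed immersion $\CM_{\infty,C}\to\BC(\CF)$.
\end{lemma}
\begin{proof}
Choose a faithful representation $V$ of $G$ over $\BQ_p$. By \cite[Proposition 3.1]{Del}, the group $G$ is the stabilizer in $GL(V)$ of finitely many tensors $s_\nu$ in $V$ and $V^\vee$. Let $\CE=\CE_b(V)$, with its induced tensors $s_{\nu,b}$. Let $w$ bound the absolute values of the weights of $\mu$ on $V$, and put
\begin{equation*}
\CF=(V^\vee\otimes\CE\ \oplus\ V\otimes\CE^\vee)(w\infty).
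\end{equation*}
A point of $\BC(\CF)$ is a pair $(\alpha,\beta)$ of meromorphic maps $V\otimes\CO\dashrightarrow\CE$ and $\CE\dashrightarrow V\otimes\CO$, with poles of order at most $w$ along $\infty$. Consider the conditions
\begin{equation*}
\alpha\beta=1,\qquad\beta\alpha=1,\qquad\alpha(s_\nu)=s_{\nu,b},
\end{equation*}
where $\alpha$ acts on dual factors through the transpose of $\beta$. Each condition is an equality of two sections of a fixed vector bundle. By (B1), they define a closed subsheaf $Z\subset\BC(\CF)$.

On $Z$, the map $\alpha$ is a meromorphic isomorphism of $G$-bundles from $\CE_1$ to $\CE_b$. So we have a map $Z\to\Gr_G$. By the choice of $w$, the map $\alpha\mapsto(\alpha,\alpha^{-1})$ identifies $\CM_{\infty,C}$ with the preimage in $Z$ of the Schubert variety, and this preimage is closed.
\end{proof}

\begin{lemma}\label{lemma4.2}
For every vector bundle $\CF$ on $X_{C^\flat}$, there are untilts $C_1,\dots,C_s$ of $C^\flat$ in characteristic zero and a closed immersion
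\begin{equation*}
\BC(\CF)\longrightarrow\prod_{j=1}^s(\BA^1_{C_j})^\diamond.
\end{equation*}
\end{lemma}
\begin{proof}
Let $D$ be a sum of distinct closed points of $X_{C^\flat}$, so many that all slopes of $\CF(-D)$ are negative. By (B2), we have an exact sequence of sheaves
\begin{equation*}
0\longrightarrow\BC(\CF)\longrightarrow\big(S\mapsto H^0(X_S,\CF|_D)\big)\longrightarrow\BC(\CF(-D)[1]).
\end{equation*}
The last term is separated, so its zero section is closed. Hence the first map is a closed immersion.

The residue field $C_y$ of a point $y\in D$ is an untilt of $C^\flat$. The preimage of $y$ in $X_S$ is the untilt of $S$ over $C_y$. After choosing a basis of the fiber of $\CF$ at each $y$, the middle term becomes the product of the $(\BA^{\mathrm{rk}\,\CF}_{C_y})^\diamond$.
\end{proof}

\subsection{The exhaustion at finite level}

\begin{proposition}\label{proposition4.3}
Let $\CM$ be a separated, reduced and partially proper rigid space over $L$. Let $\widetilde\CM\to\CM^\diamond$ be a torsor under a profinite group $\Pi$. Assume that there is a closed immersion
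\begin{equation*}
\widetilde\CM\longrightarrow\prod_{j=1}^s(\BA^1_{C_j})^\diamond,
\end{equation*}
with $C_j$ as in Lemma \ref{lemma4.2}. Then $\CM$ is Stein.
\end{proposition}
\begin{proof}
Let $f_j$ be the coordinate on $\BA^1_{C_j}$. For $e\geq 0$, let $D_{j,e}$ be the disc $|p^ef_j|\leq 1$, and put
\begin{equation*}
\CU_e=\widetilde\CM\cap\prod_jD_{j,e}^\diamond.
\end{equation*}
These are quasi-compact open subsets which increase to $\widetilde\CM$. Fix $e$. There is an open normal subgroup $\Pi'\subset\Pi$ such that $\CU_e$ and $\CU_{e+1}$ are the preimages of quasi-compact open subsets $U'\subset U$ of the rigid space $\widetilde\CM/\Pi'$.

\emph{Step 1. The space $U$ is affinoid, and $U'$ is a Weierstrass domain in $U$.}

The function $T_j=1+p^{e+2}f_j$ identifies $D_{j,e+1}$ with the rational subset $|T_j-1|\leq|p|$ of the unit torus over $C_j$. Adjoining all $p$-power roots of $T_j$ gives an affinoid perfectoid $\BZ_p(1)$-torsor $\widetilde D_j\to D_{j,e+1}$. The product
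\begin{equation*}
P=\prod_j\widetilde D_j^\flat=\Spa(R,R^+)
\end{equation*}
is affinoid perfectoid. Let $U_\infty\subset P$ be the preimage of $\CU_{e+1}$. It is closed in $P$, and it is a limit of finite \'etale covers of $\CU_{e+1}$. By (D1), it is a pro-finite \'etale cover of $U$.

By Scholze's approximation lemma \cite[Corollary 6.7 (i)]{Sch1}, there is $u_j\in\CO(\widetilde D_j^\flat)$ such that
\begin{equation*}
|p^ef_j-u_j^\sharp|\leq|p|^{1/2}\max(|p^ef_j|,1)
\end{equation*}
at every point of $\widetilde D_j$. In this formula, $\sharp$ refers to the untilt over $C_j$. It follows that $|p^ef_j|\leq 1$ if and only if $|u_j|\leq 1$. So the preimage of $U'$ in $U_\infty$ is the locus where all $|u_j|\leq 1$. Now Theorem \ref{theorem3.1} applies.

\emph{Step 2. Descent to $\CM$.}

The sets $\CU_e$ need not be stable under $\Pi$. Let $V_e\subset\CM$ be the set of points whose whole fiber in $\widetilde\CM$ lies in $\CU_e$. Put $\Gamma=\Pi/\Pi'$. The preimages of $V_e$ and $V_{e+1}$ in $\widetilde\CM/\Pi'$ are
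\begin{equation*}
\bigcap_{\gamma\in\Gamma}\gamma U'\quad\subset\quad\bigcap_{\gamma\in\Gamma}\gamma U.
\end{equation*}
The larger set is a finite intersection of affinoid open subsets of a separated space, so it is affinoid. The smaller set is a Weierstrass domain in it, defined by the translates of the functions which define $U'$. By Lemma \ref{lemma3.2}, $V_{e+1}$ is an affinoid open subset of $\CM$ and $V_e$ is a Weierstrass domain in $V_{e+1}$. This holds for every $e$.

The preimage in $\widetilde\CM$ of a quasi-compact open subset of $\CM$ is quasi-compact, so it lies in some $\CU_e$. Therefore the $V_e$ cover $\CM$.

\emph{Step 3. Relative compactness.}

Put $A=\CO(V_e)$, and let $A_1$ be the integral closure of $O_L+A^{\circ\circ}$ in $A$. Since $\CM$ is partially proper, the inclusion of $V_e$ extends to the universal compactification $\Spa(A,A_1)$, by \cite[Section 5.1]{Hub2}. This space is quasi-compact, so it maps into some $V_{e'}$ with $e'>e$. Then $\CO(V_{e'})^\circ$ maps into $A_1$, which means that $V_e$ is relatively compact in $V_{e'}$. A Weierstrass domain in a Weierstrass domain is again one. So a subsequence of the $V_e$ shows that $\CM$ is Stein.
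\end{proof}

\begin{theorem}\label{theorem4.4}
For every local Shimura datum $(G,b,\mu)$ and every compact open subgroup $K\subset G(\BQ_p)$, the rigid space $\CM_K$ is Stein.
\end{theorem}
\begin{proof}
The diamond $\CM_{\infty,C}$ is a torsor over $\CM_K^\diamond$ under $K\times\Gal(\overline L/L)$. By Lemmas \ref{lemma4.1} and \ref{lemma4.2}, it satisfies the assumption of Proposition \ref{proposition4.3}.
\end{proof}

\begin{corollary}\label{corollary4.5}
Let $d=\dim\CM_K$.
\begin{enumerate}
\item Every coherent sheaf $\CG$ on $\CM_K$ is generated by global sections, and $H^i(\CM_K,\CG)=0$ for $i>0$.
\item For $\ell\neq p$ and $m\geq 1$, we have $H^i_c(\CM_{K,C},\BZ/\ell^m)=0$ for $i<d$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) consists of Kiehl's Theorems A and B for Stein spaces \cite{Kie}.

For (2), let $V$ be a smooth affinoid of pure dimension $d$ over $C$. We have $H^i(V,\BZ/\ell^m)=0$ for $i>d$, by \cite[Theorem 7.3]{BM}. By Poincar\'e duality \cite[Section 7.5]{Hub2}, we get $H^i_c(V,\BZ/\ell^m)=0$ for $i<d$. The compactly supported cohomology of $\CM_{K,C}$ is the direct limit of that of the affinoids $V_{e,C}$.
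\end{proof}

\appendix
\section{Equations for special cycles in $\CN^h(1,n-1)$}\label{appendix}
In this appendix, we prove Theorem \ref{theorem1.4}. We use the notation of Section \ref{subsection2.3}, so that $L=\breve E$ and $k=\overline{\BF}_p$.

Let $D$ be a Cartier divisor on $\CN$. Let $z\in\CN_\eta$ be a classical point outside the support of $D$, with residue field $L'$. It extends to a map $\Spf O_{L'}\to\CN$. The intersection number $\langle z,D\rangle$ is the normalized valuation $\val_{L'}$ of the pullback of a local equation of $D$.

\begin{theorem}\label{theoremA}\leavevmode
\begin{enumerate}
\item The space $\CN_\eta$ is Stein. Let $Z$ be the generic fiber of
\begin{equation*}
\CZ(x_1)\cap\dots\cap\CZ(x_r)\cap\CY(y_1)\cap\dots\cap\CY(y_t).
\end{equation*}
Then the ideal of $Z$ is generated by global sections, and every holomorphic function on $Z$ extends to $\CN_\eta$.
\item Let $U\subset\CN_\eta$ be a quasi-compact open subset. There is a projective closed subscheme $\Sigma\subset\CN_{\mathrm{red}}$, depending only on $U$, with the following property. Let
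\begin{equation*}
D=\sum_ia_i\CZ(x_i)+\sum_jb_j\CY(y_j),\qquad a_i,b_j\in\BZ,
\end{equation*}
be a finite sum, and assume that $\CO(D)$ has degree zero on every curve in $\Sigma$. Then there are an integer $m\geq 1$ and a meromorphic function $\Psi$ on $U$ such that
\begin{equation*}
\mathrm{div}(\Psi)=mD|_U,\qquad\val_{L'}\Psi(z)=m\langle z,D\rangle,
\end{equation*}
for all classical points $z\in U$ outside the support of $D$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Given the framing, the action and the polarization are determined as quasi-homomorphisms, the latter up to a unit scalar. Their integrality is a closed condition by \cite[Proposition 2.9]{RZ}. The conditions on the height and on the Lie algebra are also closed. Thus $\CN$ is closed in the Rapoport-Zink space of the $p$-divisible group $\BX$ without additional structure.

The generic fiber of the latter space is a local Shimura variety for a general linear group, by \cite[Theorem 24.2.5]{SW2}. It is Stein by Theorem \ref{theorem4.4}. A closed analytic subspace of a Stein space is Stein. The statements on $Z$ follow from Kiehl's Theorems A and B applied to its ideal sheaf.

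(2) By (1), we may enlarge $U$ and assume that it is affinoid. Choose a flat formal model $\FU$ of $U$ which is proper over $\Spf\CO(U)^\circ$ and for which the inclusion $U\subset\CN_\eta$ extends to $\FU\to\CN$. The normalization of a suitable admissible blow-up has these properties. The module $H^1(\FU,\CO_\FU)$ is finite over $\CO(U)^\circ$, and it vanishes after inverting $p$ because $U$ is affinoid. So it is killed by some $p^\kappa$.

Let $Y$ be the reduced special fiber of $\FU$, with ideal $\Fa$. Let $\Sigma$ be a finite union of irreducible components of $\CN_{\mathrm{red}}$ which contains the image of $Y$. It is projective by \cite[Proposition 2.32]{RZ}.

Now let $D$ be as in the statement, and let $\CL$ be the pullback of $\CO(D)$ to $\FU$. A numerically trivial line bundle on a projective scheme over $\overline{\BF}_p$ has finite order (see \cite[Lemma 2.16]{Kee}). Hence some power $\CL^{m_1}$ is trivial on $Y$, and it has transition functions in $1+\Fa$. For large $e$, the bundle $\CL^{m_1p^e}$ then has transition functions in $1+p^{\kappa+2}\CO_\FU$.

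The logarithm identifies the map
\begin{equation*}
H^1(\FU,1+p^{\kappa+2}\CO_\FU)\longrightarrow H^1(\FU,1+p^2\CO_\FU)
\end{equation*}
with multiplication by $p^\kappa$ on $H^1(\FU,\CO_\FU)$, which is zero. So $\CL^m$ is trivial for $m=m_1p^e$. Let $\Psi$ be the quotient of the canonical meromorphic section of $\CO(mD)$ by a generator of $\CL^m$. Locally on $\FU$, it is a local equation of $mD$ times a unit of $\CO_\FU$. Both formulas follow.
\end{proof}

Line bundles on $\Sigma$ modulo numerical equivalence form a group of finite rank. So Theorem \ref{theoremA} (2) shows in particular that the classes of all the divisors $\CZ(x)$ and $\CY(y)$ span a finite-dimensional subspace of $\Pic(U)\otimes\BQ$, for every quasi-compact open $U\subset\CN_\eta$.

\end{document}
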